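\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sn}{\mathcal{S}_n}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wH}{\widetilde{H}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\maj}{maj}
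\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{A kicking basis for all Garsia-Haiman modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Haiman, the Garsia-Haiman module $\cH_\mu$ of a partition $\mu$ of $n$ has dimension $n!$. Bases have been constructed only for special shapes, such as hooks and the two column shapes treated by Assaf and Garsia. We construct a basis for every $\mu$. It is indexed by the standard fillings of $\mu$, it is computed by a finite triangular recursion, and its bidegrees are the statistics $\maj$ and $\inv$ of Haglund, Haiman and Loehr. Haiman's theorem is not used, so we obtain an elementary proof of the $n!$ Theorem, valid over every field, and of Macdonald positivity.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
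%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

When Macdonald \cite{Mac88} introduced his two-parameter symmetric functions in 1988, he made a conjecture which, in present notation, says that the Schur coefficients of the transformed polynomials $\wH_\mu(Z;q,t)$ lie in $\mathbb{N}[q,t]$. Five years later Garsia and Haiman \cite{GH93} proposed a bigraded $\Sn$-module $\cH_\mu$ whose character should be $\wH_\mu$. The conjecture was eventually reduced to the statement that $\dim\cH_\mu=n!$ \cite{Hai99}.

Haiman \cite{Hai01} proved this statement, the $n!$ Theorem, through the geometry of the Hilbert scheme of points in the plane. Griffeth \cite{Gri26} has recently given a second proof, which uses Cherednik algebras and the Kempf-Ness theorem. Both proofs work over $\mathbb{C}$, and neither produces a basis. Bases are known for hooks \cite{GH96,Ava00,ARR08}, and Assaf and Garsia \cite{AG09} used Orbit Harmonics to build a ``kicking basis'' for shapes with two columns. For general shapes, bases are known in the extreme degrees: the part of degree zero in one set of variables is the Garsia-Procesi module \cite{GP92,CC24}, and the part of top degree was treated by Chou \cite{Cho26}, who lists the general problem as open.

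In this paper we construct a basis of $\cH_\mu$ for every partition $\mu$ and over every field (Theorem~\ref{thm:main}). It has one element for each standard filling $S$ of $\mu$, and the bidegree of that element is the pair $(\maj(S),\inv(S))$ from the formula of Haglund, Haiman and Loehr \cite{HHL05}. That formula is the only substantial result we assume. We thus obtain an elementary proof of the $n!$ Theorem and of Macdonald positivity. To our knowledge the $n!$ Theorem was not previously known in arbitrary characteristic. The basis elements are given by a recursion, or equivalently by the finite signed sum \eqref{eqn:chains}. Unlike those of \cite{AG09}, they are not presented as products of linear factors, and we do not obtain a basis of monomials.

Section~\ref{sec:mods} recalls the statistics and the modules, and proves the form of Orbit Harmonics that we need. In Section~\ref{sec:shapes} we define a ring of functions on fillings by congruences along rows and columns, and construct a basis for it. The congruences can be checked on two columns at a time, and after transposing on two rows at a time, so that everything comes down to shapes inside a $2\times2$ square. In Section~\ref{sec:nfact} we show that these functions are polynomials on the orbit and deduce the main theorem.

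%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Macdonald polynomials and bigraded modules}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\label{sec:mods}

Our notation for symmetric functions is that of \cite{Mac95}. Throughout, $\FF$ is a field and $\mu$ is a partition of $n$ with $k$ rows and $l$ columns. Its cells are the pairs $(r,j)$ with $1\le r\le k$ and $1\le j\le\mu_r$, and row $1$ is drawn at the bottom. Summing over cells, we put $n(\mu)=\sum(r-1)$ and $n(\mu')=\sum(j-1)$.

\subsection{Macdonald polynomials}

A \emph{filling} is a map $S:\mu\to[N]=\{1,\dots,N\}$. Its \emph{content} is $\nu=(\nu_1,\dots,\nu_N)$, where $\nu_i\ge0$ counts the entries equal to $i$. Let $\cT_\nu$ be the set of fillings of $\mu$ with content $\nu$. Fillings with content $(1^n)$ are called \emph{standard}. By convention $S(0,j)=N$.

A cell $(r,j)$ is a \emph{descent} of $S$ if $S(r,j)>S(r-1,j)$. Let $a_S(r,j)$ be the number of descents in column $j$ weakly below $(r,j)$, and set
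\[
\maj(S)=\sum_{(r,j)\in\mu}a_S(r,j).
\]
For $c\in[N]$, write $a<_cb$ if $a$ comes strictly before $b$ in the list
\[
c,\ c-1,\ \dots,\ 1,\ N,\ N-1,\ \dots,\ c+1 .
\]
An \emph{inversion} of $S$ is a pair of cells $(r,j),(r,j')$ with $j<j'$ and $S(r,j)<_cS(r,j')$, where $c=S(r-1,j)$. Let $\inv(S)$ be the number of inversions. The indicator of $a<_cb$ equals $\chi(a>b)+\chi(b>c)-\chi(a>c)$, so these are the statistics of \cite{HHL05}. Define the \emph{degree polynomial}
\[
F_{\mu,\nu}(q,t)=\sum_{S\in\cT_\nu}q^{\inv(S)}t^{\maj(S)} .
\]

\begin{theorem}[\cite{HHL05}]\label{thm:HHL}
The coefficient of $z_1^{\nu_1}\cdots z_N^{\nu_N}$ in $\wH_\mu(Z;q,t)$ is $F_{\mu,\nu}(q,t)$.
\end{theorem}

Macdonald's duality $\wH_\mu(Z;q,t)=\wH_{\mu'}(Z;t,q)$, which is immediate from the triangularity conditions characterizing $\wH_\mu$ (see \cite{Hai99}), therefore gives
\begin{equation}\label{eqn:duality}
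F_{\mu,\nu}(q,t)=F_{\mu',\nu}(t,q).
\end{equation}
For a recent bijective approach to \eqref{eqn:duality}, see \cite{Haw26}. We will also use the two expansions
\begin{equation}\label{eqn:small}
\begin{aligned}
\wH_{(2,1)}&=s_3+(q+t)s_{21}+qt\,s_{111},\\
\wH_{(2,2)}&=s_4+(q+t+qt)s_{31}+(q^2+t^2)s_{22}+qt(1+q+t)s_{211}+q^2t^2s_{1111}.
\end{aligned}
\end{equation}

\subsection{Garsia-Haiman modules}

Let $\Sn$ act diagonally on $\FF[X,Y]=\FF[x_1,\dots,x_n,y_1,\dots,y_n]$. Fix an order on the cells of $\mu$ and put
\[
\Delta_\mu=\det\big(x_i^{r-1}y_i^{j-1}\big)_{i\in[n],\,(r,j)\in\mu}.
\]
This polynomial has bidegree $(n(\mu),n(\mu'))$. Let $\langle\ ,\ \rangle$ be the bilinear form for which the monomials are orthonormal.

\begin{definition}
The \emph{Garsia-Haiman module} is $\cH_\mu=\FF[X,Y]/\cI_\mu$, where
\[
\cI_\mu=\{f:\langle fg,\Delta_\mu\rangle=0\text{ for all }g\in\FF[X,Y]\}.
\]
\end{definition}

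The constant term of $f(\partial)\Delta_\mu$ is $c_\mu\langle f,\Delta_\mu\rangle$, where $c_\mu=\prod_{(r,j)\in\mu}(r-1)!\,(j-1)!$. So in characteristic zero $\cI_\mu$ is the ideal of differential operators that kill $\Delta_\mu$, and this is the usual definition. In Hilbert series, $t$ records the first degree and $q$ the second.

\subsection{Orbit Harmonics}

Garsia and Haiman \cite{GH96} compare $\cH_\mu$ with the ring of functions on an orbit, obtained by assigning numbers to the rows and columns of $\mu$. We use indeterminates in place of numbers. Let
\[
A=\FF[\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_l],\qquad \deg\alpha_r=(1,0),\quad\deg\beta_j=(0,1),
\]
and let $A_+$ be the ideal generated by the variables. If the letter $i$ occurs exactly once in a filling $T$, in the cell $(r,j)$, put $x_i(T)=\alpha_r$ and $y_i(T)=\beta_j$. For $T$ standard these are the coordinates of the \emph{orbit point} $p_T$.

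Let $R_\mu$ be the bigraded $A$-algebra of functions on standard fillings generated by the $x_i$ and $y_i$. Write $\widehat\vp$ for the class of $\vp\in R_\mu$ in $R_\mu/A_+R_\mu$. The latter ring is a quotient of $\FF[X,Y]$, and $\widehat\vp$ is found by setting $\alpha=\beta=0$ in a polynomial expression for $\vp$. The following criterion is a variant of the symmetry criterion of Garsia and Haiman used in \cite{AG09}; compare also \cite{Hai99}.

\begin{theorem}\label{thm:OH}
Suppose that $R_\mu$ has an $A$-basis of $n!$ bihomogeneous elements $\vp_S$ whose bidegrees add up to $\frac{n!}{2}(n(\mu),n(\mu'))$. Then the kernel of $\FF[X,Y]\to R_\mu/A_+R_\mu$ is $\cI_\mu$. In particular, the $\widehat\vp_S$ form a basis of $\cH_\mu$.
\end{theorem}

\begin{proof}
For all $r,j\ge1$ let $P_{(r,j)}(x,y)=\prod_{s<r}(x-\alpha_s)\prod_{c<j}(y-\beta_c)$, where $\alpha_s=0$ for $s>k$ and $\beta_c=0$ for $c>l$. For a cell $(r',j')$ of $\mu$, the value $P_{(r,j)}(\alpha_{r'},\beta_{j'})$ is nonzero exactly when $r\le r'$ and $j\le j'$. Column operations give $\Delta_\mu=\det(P_u(x_i,y_i))_{i\in[n],u\in\mu}$, so $\Delta_\mu(p_T)\ne0$ by triangularity. Define
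\[
\Tr(f)=\sum_{T\text{ standard}}\frac{f(T)}{\Delta_\mu(p_T)} .
\]
The products $f=\prod_iP_{u_i}(x_i,y_i)$ form an $A$-basis of $A[X,Y]$. For such a product, $\Tr(f)$ is the value of $\det(P_{u_{i'}}(x_i,y_i))/\Delta_\mu$ at any orbit point. This value is zero unless $u_1,\dots,u_n$ is an ordering of the cells of $\mu$, and then it is the sign of the ordering. Hence $\Tr(R_\mu)\subseteq A$, and
\begin{equation}\label{eqn:trace}
\Tr(f)|_{\alpha=\beta=0}=\langle f|_{\alpha=\beta=0},\Delta_\mu\rangle\qquad\text{for all }f\in A[X,Y].
\end{equation}
The Gram determinant
\[
\det\big(\Tr(\vp_S\vp_{S'})\big)=\frac{\det(\vp_S(T))^2}{\prod_T\Delta_\mu(p_T)}
\]
is a nonzero element of $A$ of bidegree $(0,0)$, so it is a unit. The form $\Tr(fg)$ therefore stays nondegenerate on $R_\mu/A_+R_\mu$. By \eqref{eqn:trace} it pulls back to the form $\langle fg,\Delta_\mu\rangle$ on $\FF[X,Y]$, whose radical is $\cI_\mu$.
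\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Arbitrary shapes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\label{sec:shapes}

We first construct the $\vp_S$ as functions on fillings. To show that they lie in $R_\mu$ we will have to merge letters, so we allow any content $\nu$. Let $\cE_\nu$ be the ring of all functions $\cT_\nu\to A$, bigraded by the degrees of their values, and let $e_T$ be the indicator function of $T$. Functions are extended by zero to fillings of other contents. Put $B=\FF[\beta_1,\dots,\beta_l]$, let $K$ be its field of fractions, and write $KM=K\otimes_BM$ for a $B$-submodule $M\subseteq\cE_\nu$.

\subsection{The kicking order}
\label{sec:order}

As in \cite{GP92,AG09}, the basis comes with an order that makes it triangular. Here the order is on fillings and monomials in $\alpha$ together.

Two fillings are \emph{row equivalent} if they differ by permuting entries within rows. Read the rows from bottom to top, each from left to right. Given distinct row equivalent fillings $T$ and $S$, let $(r,j)$ be the first cell where they differ, and let $c$ be their common entry at $(r-1,j)$. We put $T<S$ if $T(r,j)<_cS(r,j)$. This is a total order on each row equivalence class. It is the order of the leaves in the tree that fills the cells one at a time, with the branches at each node ordered by $<_c$. The notation $T\le S$ will always imply that $T$ and $S$ are row equivalent.

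A \emph{term} is a function $\alpha^me_T$, where $\alpha^m=\alpha_1^{m_1}\cdots\alpha_k^{m_k}$. The terms form a $K$-basis of $K\cE_\nu$, and there are finitely many of each $\alpha$-degree. The \emph{weight} of a term is
\[
\wt(\alpha^me_T)=N\sum_r r\,m_r-\sum_{(r,j)\in\mu}r\,T(r,j).
\]
It does not change if $T$ is replaced by a row equivalent filling.

\begin{definition}
The \emph{kicking order} is the partial order on terms in which $\tau<\sigma$ if either $\wt(\tau)<\wt(\sigma)$, or else $\tau=\alpha^me_T$ and $\sigma=\alpha^me_S$ with the same $m$ and with $T<S$. A function $f\in K\cE_\nu$ has \emph{leading term} $c\sigma$, where $0\ne c\in K$, if $f-c\sigma$ is a $K$-linear combination of terms $\tau<\sigma$.
\end{definition}

The order is preserved by multiplication by monomials in $\alpha$. Functions whose leading terms involve distinct $\sigma$ are linearly independent over $K$.

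We will also use a cruder test for independence. The \emph{top part} of a nonzero function is its component of largest weight. The weight makes $\cE_\nu$ a graded $A$-module, with $\alpha_r$ of weight $Nr$ and $\beta_j$ of weight $0$. Hence functions whose top parts are linearly independent over $A$ are themselves linearly independent over $A$.

\subsection{Rows and columns}

A transposition $s$ of two cells acts on $\cE_\nu$ by $(sf)(T)=f(T\circ s)$; it does not move the variables. If $s$ exchanges $(r,j)$ and $(r,j')$ with $j<j'$, call it a \emph{row transposition} and put $\delta_s=\beta_j-\beta_{j'}$. If it exchanges $(r,j)$ and $(r',j)$ with $r<r'$, call it a \emph{column transposition} and put $\delta_s=\alpha_r-\alpha_{r'}$.

\begin{definition}\label{defn:G}
Let $\cW_\nu$ be the set of $f\in\cE_\nu$ such that
\begin{equation}\label{eqn:cong}
(1-s_1)\cdots(1-s_p)f\ \in\ \delta_{s_1}\cdots\delta_{s_p}\,\cE_\nu
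\end{equation}
whenever $s_1,\dots,s_p$ are row transpositions in $p$ different rows. Define $\cC_\nu$ in the same way using column transpositions in different columns, and put $\cG_\nu=\cC_\nu\cap\cW_\nu$.
\end{definition}

This definition treats rows and columns alike, and it ignores the order of the letters. The modules $\cC_\nu$ and $\cW_\nu$ play the role of the filtrations by $x$-degree and by $y$-degree in \cite{GH96}. We will see that they are tensor products over the columns and over the rows. For a related view of $\cH_\mu$ as a fusion product over rows, see \cite{KM26}.

We begin with a single row or column. Let $z_1,\dots,z_p$ be either $\beta_1,\dots,\beta_p$ or $\alpha_1,\dots,\alpha_p$. Let $\cL(z_1,\dots,z_p)$ be the ring of functions $f:[N]^p\to A$ such that $z_j-z_{j'}$ divides $f(u)-f(v)$ whenever $v$ is obtained from $u$ by exchanging positions $j$ and $j'$. These are the conditions of Goresky, Kottwitz and MacPherson \cite{GKM98} for partial flag varieties. We need two bases of this ring.

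The first comes from Newton interpolation, which Chou \cite{Cho26} also combines with the statistic $\inv$. Fix a word $w\in[N]^p$, thought of as the row underneath. Order the rearrangements of a word by putting $v<u$ if $v_j<_{w_j}u_j$ at the first position $j$ where they differ. If $v$ is a rearrangement of $u$, let
\[
g^w_u(v)=\prod_{j=1}^p\ \prod_{i\,:\,u_j<_{w_j}i}
\left\lfloor\frac{\prod_{c\,:\,v_c=i}(z-z_c)}{\prod_{c<j\,:\,u_c=i}(z-z_c)}\right\rfloor_{z=z_j},
\]
where $\lfloor\ \rfloor$ is the quotient in long division of polynomials in $z$. For all other $v$, let $g^w_u(v)=0$.

The second is a form of the descent basis of Garsia and Stanton \cite{GS84}. Products of descent monomials over the columns of a shape were used by Carlsson and Chou \cite{CC24} for the Garsia-Procesi modules. For $u\in[N]^p$ let $a_r=\#\{s<r:u_s<u_{s+1}\}$, and put
\[
d_u=\sum\alpha_1^{b_1}\cdots\alpha_p^{b_p}\,e_v ,
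\]
where the sum is over the distinct rearrangements $((b_1,v_1),\dots,(b_p,v_p))$ of the sequence of pairs $((a_1,u_1),\dots,(a_p,u_p))$.

\begin{lemma}\label{lem:line}
\begin{enumerate}
\item[(i)] For each $w$, the $g_u^w$ form an $A$-basis of $\cL(z_1,\dots,z_p)$. The function $g^w_u$ is homogeneous and vanishes at every $v>u$. Its value at $u$ is the product of $z_j-z_{j'}$ over all $j<j'$ with $u_j<_{w_j}u_{j'}$.
\item[(ii)] The $d_u$ form an $A$-basis of $\cL(\alpha_1,\dots,\alpha_p)$. Regarding words as columns read upward, the top part of $d_u$ is $\alpha_1^{a_1}\cdots\alpha_p^{a_p}e_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) As functions of $v$, the coefficients of $\prod_{v_c=i}(z-z_c)$ lie in $\cL$, and so does the indicator of a rearrangement class. Division by a fixed monic polynomial is $A$-linear, so $g_u^w\in\cL$. Each factor is homogeneous of a degree independent of $v$. If $v$ agrees with $u$ before position $j$, then the factor indexed by $(j,i)$ is
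\[
\prod_{c\ge j\,:\,v_c=i}(z_j-z_c).
\]
This gives the value at $u$. It also gives the vanishing at $v>u$, on taking $j$ to be the first difference and $i=v_j$. In particular the $g^w_u$ are independent.

Now let $f\in\cL$ be nonzero and supported on one rearrangement class, and let $u$ be the largest word in its support. If $j<j'$ and $u_j<_{w_j}u_{j'}$, then exchanging these positions gives a larger word, so $z_j-z_{j'}$ divides $f(u)$. These differences are pairwise coprime, so $g_u^w(u)$ divides $f(u)$. Subtracting a multiple of $g^w_u$ and repeating shows that the $g_u^w$ span.

(ii) Exchanging two positions of $v$ exchanges the corresponding variables in $d_u(v)$, so $d_u\in\cL$. The integers $Na_r-u_r$ weakly increase with $r$, and each one determines the pair $(a_r,u_r)$. By the rearrangement inequality, $\sum_r r(Nb_r-v_r)$ attains its maximum only at the original sequence. This identifies the top part and shows that the $d_u$ are independent over $A$.

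The degree of $d_u$ is the major index of the reverse of $u$. For $w=N\cdots N$, the degree of $g^w_u$ is the ordinary inversion number of $u$. These two statistics are equidistributed on $[N]^p$ by MacMahon's theorem (see \cite{Foa68}). So the span of the $d_u$ has the same Hilbert series as $\cL$, and the two are equal.
\end{proof}

For a filling $S$, write $S_r$ for its $r$th row and $S^j$ for its $j$th column. Let $w(r)$ consist of the first $\mu_r$ entries of $S_{r-1}$. Using the variables $\beta$ in the rows, define
\[
g_S(T)=\prod_r g^{w(r)}_{S_r}(T_r),\qquad d_S(T)=\prod_jd_{S^j}(T^j).
\]
Define also
\[
\eps_S=\prod_{\text{inversions }(r,j),(r,j')}(\beta_j-\beta_{j'}),\qquad
\alpha^{m(S)}=\prod_{(r,j)\in\mu}\alpha_r^{a_S(r,j)} .
\]

\begin{proposition}\label{prop:bases}
Inside the ring of functions on all fillings $\mu\to[N]$, and with tensor products taken over $A$, we have
\begin{equation}\label{eqn:tensor}
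\bigoplus_\nu\cW_\nu=\bigotimes_r\cL(\beta_1,\dots,\beta_{\mu_r}),\qquad
\bigoplus_\nu\cC_\nu=\bigotimes_j\cL(\alpha_1,\dots,\alpha_{\mu'_j}).
\end{equation}
Moreover, as $S$ ranges over $\cT_\nu$:
\begin{enumerate}
\item[(i)] The $g_S$ form an $A$-basis of $\cW_\nu$. The function $g_S$ has bidegree $(0,\inv(S))$ and leading term $\eps_Se_S$.
\item[(ii)] The $d_S$ form an $A$-basis of $\cC_\nu$. The function $d_S$ has bidegree $(\maj(S),0)$ and leading term $\alpha^{m(S)}e_S$.
\item[(iii)] $\cG_\nu$ is a bigraded $A$-algebra, and it contains $x_i$ and $y_i$ whenever $\nu_i=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cL_r$ be the factor for row $r$, let $E$ be the module of all functions of the first row, and let $M=\cL_2\otimes\cdots\otimes\cL_k$. By induction on the number of rows, $M$ is the module of functions of the remaining rows that satisfy \eqref{eqn:cong}. So the conditions \eqref{eqn:cong} on $f$ say that $f\in E\otimes M$, and that $(1-s)f\in\delta_s(E\otimes M)$ for each transposition $s$ in the first row. Since $M$ is free by Lemma~\ref{lem:line}, this means that $f\in\cL_1\otimes M$. The same argument applies to columns, which proves \eqref{eqn:tensor}.

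Suppose that $\{f_a\}$ is a basis of one free module and that, for each $a$, $\{f'_{ab}\}_b$ is a basis of another. Then $\{f_a\otimes f'_{ab}\}$ is a basis of their tensor product. Applying this one row at a time, Lemma~\ref{lem:line} shows that the $g_S$ are a basis. If $T>S$, then $g_S(T)=0$ because the factor for the lowest row in which they differ vanishes. This proves (i). Part (ii) follows from Lemma~\ref{lem:line} because the weight is additive over columns.

By \eqref{eqn:tensor}, $\cW_\nu$ and $\cC_\nu$ are rings. The function $x_i$ is fixed by row transpositions. The function $y_i$ is a sum over rows of the element of $\cL_r$ that equals $\beta_j$ if $i$ is in position $j$ and equals $0$ if $i$ is absent. So both lie in $\cW_\nu$, and by symmetry both lie in $\cC_\nu$.
\end{proof}

Multiplying by a nonzero element of $B$ does not affect divisibility by differences of the $\alpha_r$. Hence $K\cC_\nu\cap\cE_\nu=\cC_\nu$, and
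\begin{equation}\label{eqn:saturated}
\cG_\nu=K\cC_\nu\cap\cW_\nu .
\end{equation}

\subsection{A recursive construction}

We look for an element of $\cG_\nu$ whose leading term $\eps_S\alpha^{m(S)}e_S$ combines those of $g_S$ and $d_S$. Call a term $\sigma=\alpha^me_T$ \emph{admissible} if $\alpha^{m(T)}$ divides $\alpha^m$, and put
\[
b_\sigma=\begin{cases}\alpha^{m-m(T)}\,d_T&\text{if $\sigma$ is admissible,}\\[2pt] \alpha^m\,g_T/\eps_T&\text{otherwise.}\end{cases}
\]
In both cases $b_\sigma=\sigma+\sum_{\tau<\sigma}b_{\sigma\tau}\,\tau$. The terms $\tau$ that occur have the same $\alpha$-degree as $\sigma$, and the coefficients $b_{\sigma\tau}\in K$ are homogeneous of degree zero. So the $b_\sigma$ form a $K$-basis of $K\cE_\nu$, and those with $\sigma$ admissible span $K\cC_\nu$.

Starting from $\alpha^{m(S)}g_S$, we repeatedly kick out a maximal term $\sigma$ by subtracting a multiple of $b_\sigma$, until nothing is left. We then add up the multiples that were used for admissible terms.

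\begin{definition}\label{defn:phi}
Define a $K$-linear map $\pi$ on $K\cE_\nu$ recursively by
\[
\pi(\sigma)=\chi(\sigma\text{ is admissible})\,b_\sigma-\sum_{\tau<\sigma}b_{\sigma\tau}\,\pi(\tau).
\]
For $S\in\cT_\nu$, put $\vp_S=\pi(\alpha^{m(S)}g_S)$.
\end{definition}

Unwinding the recursion gives
\begin{equation}\label{eqn:chains}
\vp_S=\sum_{T\le S}g_S(T)\sum_{\sigma_0>\sigma_1>\dots>\sigma_p}(-1)^p\,b_{\sigma_0\sigma_1}\cdots b_{\sigma_{p-1}\sigma_p}\;b_{\sigma_p},
\end{equation}
where the inner sum is over chains of terms of $\alpha$-degree $\maj(S)$, of any length $p\ge0$, with $\sigma_0=\alpha^{m(S)}e_T$ and with $\sigma_p$ admissible.

For example, let $\mu=(2,1)$, and write $ab|c$ for the standard filling with bottom row $ab$ and top entry $c$. Take $S=23|1$, so that $g_S=e_{23|1}+e_{32|1}$ and $\alpha^{m(S)}=1$. The chains that contribute are $e_{23|1}$, $e_{32|1}$ and $e_{23|1}>e_{13|2}>e_{31|2}$. They give $\vp_S=d_{23|1}+d_{32|1}+d_{31|2}=1$. The full list is
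\[
\begin{array}{c|cccccc}
S&23|1&32|1&31|2&13|2&12|3&21|3\\\hline
(\maj,\inv)&(0,0)&(0,1)&(0,1)&(1,0)&(1,0)&(1,1)\\
\vp_S&1&\beta_1-y_2&\beta_1-y_1&x_2-\alpha_1&x_3-\alpha_1&(x_3-\alpha_1)(\beta_1-y_1)
\end{array}
\]
Up to sign, the resulting $\widehat\vp_S$ are the ones found for this shape in \cite{AG09}.

In general \eqref{eqn:chains} has denominators, and it is not clear that $\vp_S$ lies in $\cG_\nu$. The next result turns this into a question about Hilbert series. Let $\cA_\nu\subseteq\cW_\nu$ be the free $A$-module spanned by the $\alpha^{m(S)}g_S$. Its Hilbert series is
\begin{equation}\label{eqn:series}
\frac{F_{\mu,\nu}(q,t)}{(1-t)^k(1-q)^l}.
\end{equation}
Let $\rho$ be the $K$-linear map on $K\cE_\nu$ that fixes $\alpha^mg_T$ if $\alpha^me_T$ is admissible and kills it otherwise. Thus $\rho(\cW_\nu)=\cA_\nu$.

\begin{proposition}\label{prop:bound}
The maps $\rho:K\cC_\nu\to K\cA_\nu$ and $\pi:K\cA_\nu\to K\cC_\nu$ are mutually inverse, and they preserve bidegrees and admissible leading terms. In particular, $\vp_S$ has bidegree $(\maj(S),\inv(S))$ and leading term $\eps_S\alpha^{m(S)}e_S$. The Hilbert series of $\cG_\nu$ is coefficientwise at most \eqref{eqn:series}, and the following are equivalent:
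\begin{enumerate}
\item[(a)] the Hilbert series of $\cG_\nu$ equals \eqref{eqn:series};
\item[(b)] $\vp_S\in\cW_\nu$ for all $S\in\cT_\nu$;
\item[(c)] the $\vp_S$ form an $A$-basis of $\cG_\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
The recursion says that $\pi$ fixes $b_\sigma$ if $\sigma$ is admissible and kills it otherwise. So $\pi$ and $\rho$ are projections onto $K\cC_\nu$ and $K\cA_\nu$ with the same kernel, and they restrict to inverse isomorphisms. Each is a coordinate projection in a basis that is unitriangular for the kicking order, with coefficients of degree zero, namely $\{b_\sigma\}$ or $\{\alpha^mg_T/\eps_T\}$. Hence each preserves bidegrees and admissible leading terms.

It follows that $\rho$ embeds $\cG_\nu$ in $\cA_\nu$, which gives the bound. If (a) holds, then $\rho(\cG_\nu)=\cA_\nu$. So $\pi(\cA_\nu)=\cG_\nu$, and (b) holds. If (b) holds, then $\vp_S\in\cG_\nu$ by \eqref{eqn:saturated}. The functions $\alpha^m\vp_S$ have distinct leading terms, so the $\vp_S$ span a free submodule with Hilbert series \eqref{eqn:series}. By the bound, this submodule is all of $\cG_\nu$, which is (c). Clearly (c) implies (a).
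\end{proof}

\subsection{Symmetry of the Hilbert series}

Call $\mu$ \emph{good} if conditions (a)--(c) hold for all $N$ and $\nu$. We show that every partition is good. The symmetry we use is the one that exchanges $q$ and $t$.

\begin{proposition}\label{prop:transpose}
If $\mu$ is good, then so is $\mu'$.
\end{proposition}

\begin{proof}
Transposing fillings and exchanging $\alpha$ with $\beta$ identifies the rings $\cG_\nu$ for $\mu$ and for $\mu'$, and exchanges the two degrees. By \eqref{eqn:duality}, condition (a) is preserved.
\end{proof}

\begin{proposition}\label{prop:reduce}
Suppose that for all $j<j'$ the partition formed by columns $j$ and $j'$ of $\mu$ is good. Then $\mu$ is good.
\end{proposition}

\begin{proof}
If $l=1$, then $\cG_\nu=\cC_\nu$ and (a) follows from Proposition~\ref{prop:bases}. So assume $l\ge2$ and fix $j<j'$. Let $D$ be the product of the differences $\beta_c-\beta_{c'}$ over all $c<c'$ with $(c,c')\ne(j,j')$, and let $B_{jj'}=B[1/D]$.

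For a filling $T$, let $T'$ be its restriction to columns $j$ and $j'$. For $S\in\cT_\nu$, form $\vp_{S'}$ for the two column shape, using the variables $\beta_j,\beta_{j'}$ and the same $N$, and put
\[
\psi_S(T)=\vp_{S'}(T')\prod_{c\ne j,j'}d_{S^c}(T^c).
\]

We claim that $\psi_S\in B_{jj'}\cG_\nu$. By hypothesis, $\vp_{S'}$ satisfies both sets of congruences for the two column shape. So $\psi_S\in\cC_\nu$ by \eqref{eqn:tensor}. Also by \eqref{eqn:tensor}, $\psi_S$ is an $A$-linear combination of products $\prod_rf_r(T_r)$ of the following kind. Each $f_r$ is a function of the entries in columns $j,j'$, multiplied by the indicator of prescribed entries in the other columns. It satisfies the congruence for positions $j,j'$ whenever row $r$ contains both. Then $Df_r$ satisfies the congruences for all pairs of positions, so $D^k\psi_S\in\cW_\nu$. This proves the claim.

Next, $\psi_S$ has leading term $\eps_{S'}\alpha^{m(S)}e_S$. Indeed, the weight is additive over columns. So the terms of largest weight have the form $\alpha^{m(S)}e_T$, where $T$ agrees with $S$ outside the two columns and $T'\le S'$. Such a $T$ satisfies $T\le S$, because the comparison involves only the first cell of difference and the cell beneath it. Furthermore, whether $(r,j),(r,j')$ is an inversion depends only on columns $j$ and $j'$. Hence $\eps_{S'}/\eps_S$ is a unit of $B_{jj'}$.

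By the claim, $\rho(\alpha^m\psi_S)\in B_{jj'}\cA_\nu$. By Proposition~\ref{prop:bound}, its expansion in the basis $\{\alpha^{m'}g_T:\alpha^{m'}e_T\text{ admissible}\}$ is $(\eps_{S'}/\eps_S)\,\alpha^{m+m(S)}g_S$ plus a combination of basis elements indexed by smaller terms. In each $\alpha$-degree, these expansions form a finite triangular matrix over $B_{jj'}$ with units on the diagonal. Therefore $\rho(B_{jj'}\cG_\nu)=B_{jj'}\cA_\nu$, and applying $\pi$ gives $\vp_S\in B_{jj'}\cW_\nu$.

Thus the coordinates of $\vp_S$ in the $K$-basis $\{\alpha^mg_T\}$ lie in $B_{jj'}$ for every pair $j<j'$. By unique factorization, the intersection of these rings is $B$. So $\vp_S\in\cW_\nu$, which is condition (b).
\end{proof}

\begin{proposition}\label{prop:base}
The partitions $(2)$, $(2,1)$ and $(2,2)$ are good.
\end{proposition}

\begin{proof}
For $\mu=(2)$ we have $\cG_\nu=\cW_\nu=\cA_\nu$. Let $\mu$ be $(2,1)$ or $(2,2)$, and let $V$ be the space of functions $\cT_\nu\to\FF$. Let $U_i\subseteq V$ be the subspace killed by all products $(1-s_0)\cdots(1-s_i)$, where $s_0,\dots,s_i$ are column transpositions in different columns. Define $V_j$ in the same way using rows. Expanding \eqref{eqn:cong} in powers of $\alpha_1-\alpha_2$ and $\beta_1-\beta_2$ gives
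\[
\cG_\nu=\FF[\alpha_1,\beta_1]\otimes\bigoplus_{i,j\ge0}(\alpha_1-\alpha_2)^i(\beta_1-\beta_2)^j\,(U_i\cap V_j).
\]
The same formula with $U_i$ or $V_j$ in place of $U_i\cap V_j$ describes $\cC_\nu$ or $\cW_\nu$. By Proposition~\ref{prop:bases}, therefore,
\[
\dim U_i=\#\{S:\maj(S)\le i\},\qquad\dim V_j=\#\{S:\inv(S)\le j\}.
\]
Let $n_{ij}$ count the $S\in\cT_\nu$ with $\maj(S)\le i$ and $\inv(S)\le j$. Given the upper bound in Proposition~\ref{prop:bound}, it suffices to show that $\dim(U_i\cap V_j)\ge n_{ij}$. This is clear if $U_i=V$ or $V_j=V$. By \eqref{eqn:small} we have $n_{00}=1$, and $U_0\cap V_0$ contains the constants. This settles $(2,1)$.

For $(2,2)$ three cases remain. Let $p$ be the number of distinct letters that occur. By \eqref{eqn:small}, $n_{10}=n_{01}=p$. Let $\xi_a(T)$ be the number of times the letter $a$ occurs in the top row of $T$. This function is fixed by row transpositions and is a sum of functions of one column each, so it lies in $U_1\cap V_0$. Fix one letter $a_0$ that occurs. The $p$ functions consisting of $1$ and the $\xi_a$ for the other occurring letters are independent: exchanging an $a$ in the top row with an $a_0$ in the bottom row changes $\xi_a$ by $1$ and changes none of the others. This handles $(i,j)=(1,0)$, and $(0,1)$ is symmetric.

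Finally, by \eqref{eqn:small} the number of fillings with $\maj=\inv=2$ is $\chi(p=4)$. Hence
\[
n_{11}=\dim U_1+\dim V_1-\dim V+\chi(p=4),
\]
and we need only show that $U_1+V_1\ne V$ when $p=4$. In that case the fillings are permutations of four letters. The nonzero functional $f\mapsto\sum_T\mathrm{sgn}(T)f(T)$ kills $U_1$, as one sees by summing over each orbit of the two column transpositions. It kills $V_1$ for the same reason.
\end{proof}

\begin{theorem}\label{thm:free}
For every partition $\mu$ and every content $\nu$, the functions $\vp_S$ with $S\in\cT_\nu$ form an $A$-basis of $\cG_\nu$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:base} and~\ref{prop:reduce}, every partition with at most two rows is good. By Proposition~\ref{prop:transpose}, so is every partition with at most two columns. By Proposition~\ref{prop:reduce} again, every partition is good.
\end{proof}

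%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The $n!$ Theorem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\label{sec:nfact}

Proposition~\ref{prop:bases} shows that $R_\mu\subseteq\cG_{(1^n)}$. To apply Theorem~\ref{thm:OH}, we need the reverse inclusion.

\subsection{Polynomial representatives}

Renaming or merging letters commutes with permuting cells. Pulling functions back along such an operation therefore preserves the congruences \eqref{eqn:cong}. Suppose that $N\ge2$ and $\nu_N=1$. For $T\in\cT_\nu$, let $T^-$ be the filling obtained by changing $N$ to $N-1$, and let $\nu^-$ be its content. We regard $\cG_{\nu^-}$ as a subring of $\cG_\nu$ by pullback.

\begin{proposition}\label{prop:generate}
If $N\ge 2$ and $\nu_N=1$, then $\cG_\nu$ is generated as a ring by $\cG_{\nu^-}$, $x_N$ and $y_N$.
\end{proposition}

\begin{proof}
Let $r(T)$ be the row of $T$ containing $N$. For each $S\in\cT_\nu$ we construct a function $f_S\in\cG_\nu$ of bidegree $(\maj(S),\inv(S))$.

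First suppose that $r(S)>1$. Here we use a cyclic shift like the one in the recursion of Knop and Sahi \cite{KS97}. Let $T^+$ be obtained from $T$ by changing $N$ to $1$ and adding $1$ to every other entry, and put
\[
f_S(T)=x_N(T)\,\vp_{S^+}(T^+).
\]
The relation $a<_cb$ is invariant under a simultaneous cyclic shift of $a$, $b$ and $c$, and the bottom row of $S$ does not contain $N$. So $\inv(S^+)=\inv(S)$. The cell containing $N$ is a descent of $S$ but not of $S^+$. The cell above it, if there is one, is a descent of $S^+$ but not of $S$. All other descents agree, so $\maj(S)=\maj(S^+)+1$. Thus $f_S$ has the required bidegree.

A term $\alpha^me_{T^+}$ of $\vp_{S^+}$ becomes the term $\alpha_{r(T)}\alpha^me_T$ of $f_S$, and its weight increases by the constant $\sum_r r\mu_r$. Hence the top part of $f_S$ is nonzero at $S$ and is supported on the $T$ with $T^+\le S^+$.

Now suppose that $S(1,j_0)=N$. Let $J=\{j>j_0:S(1,j)=N-1\}$, and put
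\[
f_S(T)=\vp_{S^-}(T^-)\prod_{j\in J}\big(y_N(T)-\beta_j\big),
\]
where $S^-$ is still regarded as a filling with values in $[N]$. The fillings $S$ and $S^-$ have the same descents. They have the same inversions above the bottom row, because $<_N$ and $<_{N-1}$ agree on $[N-1]$. In the bottom row, $S$ has $|J|$ more inversions than $S^-$. So again $f_S$ has the required bidegree.

We have $\wt(\alpha^me_T)=\wt(\alpha^me_{T^-})-r(T)$. So no term of $f_S$ has larger weight than $\alpha^{m(S)}e_S$, and a term of equal weight must have $r(T)=1$ and $T^-\le S^-$. The coefficient of $\alpha^{m(S)}e_S$ is $\eps_{S^-}\prod_{j\in J}(\beta_{j_0}-\beta_j)$, which is nonzero. If $T^-=S^-$ and $T$ has its $N$ in the bottom row to the right of column $j_0$, then $f_S(T)=0$.

In both cases the top part of $f_S$ is supported on the row equivalence class of $S$, and all fillings in one class fall under the same case. Order such a class by $T^+$ in the first case. In the second case order it by $T^-$, breaking ties by the column of $N$. The top parts are then triangular with nonzero diagonal, so by Section~\ref{sec:order} the $f_S$ are independent over $A$. Their span has Hilbert series \eqref{eqn:series}, and so it is all of $\cG_\nu$. Therefore
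\[
\cG_\nu=x_N\,\cG_\nu+\FF[y_N]\,\cG_{\nu^-},
\]
and the result follows by induction on degree.
\end{proof}

\begin{theorem}\label{thm:RG}
We have $R_\mu=\cG_{(1^n)}$.
\end{theorem}

\begin{proof}
For $0\le i<n$, let $\cG^{(i)}\subseteq\cG_{(1^n)}$ be the pullback of $\cG_{(1^i,n-i)}$ along the map that changes every entry larger than $i$ to $i+1$. Then $\cG^{(0)}=A$ and $\cG^{(n-1)}=\cG_{(1^n)}$. Definition~\ref{defn:G} ignores the order of the letters, so for $i\ge 1$ we may apply Proposition~\ref{prop:generate} with $i$ and $i+1$ in the roles of $N$ and $N-1$. It shows that $\cG^{(i)}$ is generated by $\cG^{(i-1)}$, $x_i$ and $y_i$.
\end{proof}

\subsection{The kicking basis}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\mu$ be any partition of $n$, and let $\FF$ be any field. As $S$ ranges over the standard fillings of $\mu$, the functions $\vp_S$ of Definition~\ref{defn:phi} form an $A$-basis of $R_\mu$, and the $\widehat\vp_S$ form a basis of $\cH_\mu$. The element $\widehat\vp_S$ has bidegree $(\maj(S),\inv(S))$. In particular, $\dim_\FF\cH_\mu=n!$.
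\end{theorem}

\begin{proof}
The first assertion combines Theorems~\ref{thm:free} and~\ref{thm:RG}, and the bidegrees are given by Proposition~\ref{prop:bound}. Each cell above the bottom row is a descent in exactly half of the standard fillings, so $a_S(r,j)$ has average $(r-1)/2$. Each of the $n(\mu')$ pairs of cells in a common row is an inversion in exactly half of them, as one sees by exchanging the two entries. So the bidegrees add up to $\frac{n!}2(n(\mu),n(\mu'))$, and Theorem~\ref{thm:OH} applies.
\end{proof}

The corresponding derivatives of $\Delta_\mu$ can be written directly in terms of the values \eqref{eqn:chains}, without first finding polynomial expressions for the $\vp_S$.

\begin{corollary}
Let $\FF=\QQ$. For $S$ standard, put $a=n(\mu)-\maj(S)$ and $b=n(\mu')-\inv(S)$. Then
\[
\widehat\vp_S(\partial)\Delta_\mu=\frac{c_\mu}{a!\,b!}\sum_{T\text{ standard}}\frac{\vp_S(T)}{\Delta_\mu(p_T)}
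\Big(\sum_{(r,j)\in\mu}\alpha_r\,x_{T(r,j)}\Big)^{a}\Big(\sum_{(r,j)\in\mu}\beta_j\,y_{T(r,j)}\Big)^{b}.
\]
In particular, the right side does not depend on $\alpha$ and $\beta$, and these $n!$ polynomials form a basis for the span of all partial derivatives of $\Delta_\mu$.
\end{corollary}

\begin{proof}
Let $M$ be a monomial of bidegree $(a,b)$. Applying $M(\partial)$ to the right side gives $c_\mu\Tr(\vp_SM)$. This element of $A$ has bidegree $(0,0)$, so by \eqref{eqn:trace} it equals $c_\mu\langle\widehat\vp_SM,\Delta_\mu\rangle$. That is the result of applying $M(\partial)$ to the left side. Both sides have bidegree $(a,b)$ in $X,Y$, so they are equal. Finally, $f\mapsto f(\partial)\Delta_\mu$ is an isomorphism from $\cH_\mu$ to the span of the derivatives.
\end{proof}

\begin{corollary}
The $\widehat\vp_S$ constructed over $\QQ$ form a $\ZZ$-basis of $\ZZ[X,Y]/(\cI_\mu\cap\ZZ[X,Y])$.
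\end{corollary}

\begin{proof}
Formula \eqref{eqn:chains} has integer coefficients, and its denominators are products of differences $\beta_j-\beta_{j'}$. By Theorem~\ref{thm:free} and Gauss's lemma, $\vp_S$ takes values in $\ZZ[\alpha,\beta]$. Modulo any prime $p$ it reduces to the function $\vp_S$ constructed over $\FF_p$.

Let $L$ be the $\ZZ[\alpha,\beta]$-span of the $\vp_S$, and let $L'$ be the $\ZZ[\alpha,\beta]$-algebra generated by the $x_i$ and $y_i$. Since the $\vp_S$ stay independent modulo every prime, $L$ contains every element of $\QQ L$ with values in $\ZZ[\alpha,\beta]$. So $L'\subseteq L$. By Theorem~\ref{thm:main} over $\FF_p$, the map $L'\to L/pL$ is onto for every $p$. Each bidegree of $L$ is finitely generated, so $L'=L$. Hence $L/(\alpha,\beta)L$ is a quotient of $\ZZ[X,Y]$ that is free on the $\widehat\vp_S$ and becomes $\cH_\mu$ over $\QQ$.
\end{proof}

Since Theorem~\ref{thm:free} covers every content, it also determines the character. This recovers the positivity theorem of Haiman \cite{Hai01}.

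\begin{corollary}
Over $\QQ$, the bigraded Frobenius character of $\cH_\mu$ is $\wH_\mu(Z;q,t)$. In particular, the Schur coefficients of $\wH_\mu(Z;q,t)$ lie in $\mathbb{N}[q,t]$.
\end{corollary}

\begin{proof}
Merging letters identifies $\cT_\nu$ with the set of orbits of the Young subgroup $\mathcal{S}_\nu$ on standard fillings. A function satisfies \eqref{eqn:cong} if and only if its pullback does, so $\cG_\nu$ is the ring of $\mathcal{S}_\nu$-invariants in $R_\mu$. By Theorem~\ref{thm:main} and complete reducibility, $R_\mu\cong A\otimes\cH_\mu$ as bigraded $\Sn$-modules. Theorem~\ref{thm:free} now shows that the $\mathcal{S}_\nu$-invariants of $\cH_\mu$ have Hilbert series $F_{\mu,\nu}(q,t)$. This Hilbert series is the coefficient of $z_1^{\nu_1}\cdots z_N^{\nu_N}$ in the Frobenius character, so Theorem~\ref{thm:HHL} completes the proof.
\end{proof}

\end{document}
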